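\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\def\eps{\varepsilon}
\def\F{\mathcal{F}}
\def\PD{\mathrm{PD}}

\begin{document}
\title{The genealogy of an adapting population with a general\\ distribution of fitness effects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-.6in}
\begin{abstract}
We study the Wright-Fisher model of $N$ asexual individuals in which mutations occur at a fixed rate and have random effects, beneficial or deleterious. We find the limiting genealogy as $N\to\infty$, for arbitrary initial conditions. If the beneficial effects have a density with a light tail, then, whatever its shape, ancestral lines stay apart for $a_N$ generations and then follow the Bolthausen-Sznitman coalescent on the time scale $a_N$. Here $a_N$ solves $E[e^{a\xi}]=N$, where $\xi$ is the change in log fitness at one birth. For exponential tails, the limit is the same coalescent observed along a discrete set of times, and does not depend on the mutation rate. For heavy tails, the limit is a star. This establishes, for this model, the universality predicted by Neher and Hallatschek and by Desai, Walczak, and Fisher. We also show that the prediction fails when all mutations have the same effect.
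\end{abstract}

\section{Introduction}

When a large asexual population adapts, many beneficial mutations compete at once, and the whole population descends from a few unusually fit individuals of the recent past. Following work of Brunet, Derrida, Mueller, and Munier \cite{bdmm} on noisy traveling waves, Desai, Walczak, and Fisher \cite{dwf} and Neher and Hallatschek \cite{nh} predicted that the genealogy of a sample is then the Bolthausen-Sznitman coalescent, preceded by a period without mergers. The value of this prediction lies in its claimed universality. It should not matter how individual mutations affect fitness, which is fortunate because this is rarely known.

Schweinsberg \cite{schI,schII} proved the prediction for a Moran model in which all mutations are beneficial and have the same effect. He assumed that this effect and the mutation rate tend to zero at restricted rates, and he left faster mutation as an open problem. For equal effects and fixed parameters, bounds on the speed of adaptation were obtained in \cite{yec,kelly}. Real mutations have unequal effects, and many are harmful. Models in which the effects are drawn from a distribution have been studied at length by nonrigorous methods \cite{gl,psk,good,fisher}, but we know of no rigorous description of their genealogy.

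In this paper we consider the standard model of this kind. Each generation has $N$ individuals, and individual $i$ of generation $t$ has log fitness $z_i(t)\in\mathbb R$. Fix a finite measure $\nu$ on $\mathbb R\setminus\{0\}$. Its total mass is the mutation rate, and once normalized it is the distribution of fitness effects. Independently, each member of generation $t+1$ chooses $i$ as its parent with probability proportional to $e^{z_i(t)}$. Its log fitness is that of its parent plus an independent copy of $\xi$, the sum of the points of a Poisson process with intensity $\nu$.

We keep $\nu$ fixed and let $N\to\infty$. For light, exponential, and heavy tails, we show that the genealogy is the Bolthausen-Sznitman coalescent run with a deterministic clock. The clock is respectively continuous, discrete, or infinitely fast. No assumption is made about the deleterious mutations or the initial population, so the results hold in particular at equilibrium. The model with equal effects turns out to be an exception. Our results do not contain those of \cite{schII}, which concern weak selection in continuous time, and our proofs do not use them.

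Section \ref{main} states the results, and section \ref{heur} explains them and discusses related work. Sections \ref{one} to \ref{couple} prove Theorem \ref{light}. The other two theorems are proved in sections \ref{expsec} and \ref{latsec}.

\section{Assumptions and Main Results}\label{main}

For $\beta\ge0$ and $y\in\mathbb R$, let
$$K(\beta)=\log E[e^{\beta\xi}]=\int(e^{\beta x}-1)\,\nu(dx),\qquad \bar F(y)=P(\xi\ge y).$$
We consider three alternative assumptions.

\medskip
{\bf A1} (light tails): The restriction of $\nu$ to $(0,\infty)$ is nonzero and has a density $g$ with $g(x)\le Ce^{-x^p}$ for some $C$ and some $p>1$.

\medskip
{\bf A2} (exponential tails): On some half-line $(y_0,\infty)$, the law of $\xi$ has a positive density $f$, and for some $\gamma\in(0,\infty)$ we have $f(y+u)/f(y)\to e^{-\gamma u}$ as $y\to\infty$, locally uniformly in $u$.

\medskip
{\bf A3} (heavy tails): We have $\bar F>0$ and $\bar F(y+1)/\bar F(y)\to1$ as $y\to\infty$.

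\medskip
\noindent Assumption A1 covers every bounded density with bounded support, as well as Gaussian tails. Assumption A2 holds for exponential and gamma distributed beneficial effects. Assumption A3 holds for Pareto, lognormal, and stretched exponential effects. These examples are checked in section \ref{examples}.

Generation $0$ is arbitrary. It may be random and may depend on $N$. Fix $n$, let $T=T_N$ be any integer with $T\ge2(\log\log N)^2$, and sample $n$ individuals uniformly from generation $T$. Let $\Pi_N(j)$ be the partition of $\{1,\dots,n\}$ that groups the sampled individuals by their ancestor in generation $(T-j)_+$. Let $(\Pi(u),u\ge0)$ be the Bolthausen-Sznitman coalescent started from $n$ singletons. In this Markov chain, when there are $b$ blocks, each set of $k\ge2$ blocks merges at rate $\int_0^1y^{k-2}(1-y)^{b-k}\,dy$.

\begin{Theo}\label{light}
Assume A1, and let $a_N$ be the positive solution of $K(a_N)=\log N$. Then
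$$\big(\Pi_N(\lfloor a_Nu\rfloor),u\ge0\big)\Rightarrow\big(\Pi((u-1)_+),u\ge0\big)$$
in the Skorohod topology.
\end{Theo}

Thus $\nu$ affects the limit only through $a_N$. If the support of $g$ has right endpoint $s$, then $a_N\sim s^{-1}\log\log N$. If $g(x)$ is proportional to $e^{-x^2/2\sigma^2}$, then $a_N\sim\sigma^{-1}\sqrt{2\log\log N}$.

\begin{Theo}\label{expo}
Assume A2. Let $j_0=\lfloor\gamma\rfloor+1$, and define
$$\tau(j)=0\ \text{ for }j<j_0,\qquad \tau(j)=\log\frac{j_0}{\gamma}+(j-j_0)\log\Big(1+\frac1\gamma\Big)\ \text{ for }j\ge j_0.$$
Then the finite-dimensional distributions of $(\Pi_N(j))_{j\ge0}$ converge to those of $(\Pi(\tau(j)))_{j\ge0}$. If instead A3 holds, then $\Pi_N(1)$ has a single block with probability tending to one.
\end{Theo}

For exponential effects with mean $\bar s$, we have $\gamma=1/\bar s$. In the limit, two individuals then have a common ancestor about $2/\bar s$ generations ago on average, regardless of the mutation rate. As $\gamma\to\infty$, we have $\tau(\lfloor\gamma u\rfloor)\to(u-1)_+$, which is the clock of Theorem \ref{light}.

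Our last result shows that the density in A1 cannot simply be dropped.

\begin{Theo}\label{lattice}
Suppose $\nu=\mu\delta_s$ with $\mu,s>0$, and the initial log fitnesses are multiples of $s$. Define $a_N$ as in Theorem \ref{light}. There is no subsequence along which the conclusion of that theorem holds for all $n$.
\end{Theo}

\section{Heuristics and Background}\label{heur}

\subsection{The Bolthausen-Sznitman coalescent}\label{bs}

Let $\Gamma_1<\Gamma_2<\cdots$ be a rate one Poisson process, and let $0<\alpha<1$. The sequence $(\Gamma_k^{-1/\alpha})_{k\ge1}$, normalized to sum to one, has the Poisson-Dirichlet distribution $\PD(\alpha,0)$ \cite{py}. The sum of its squares has mean $1-\alpha$.

Given a probability vector $W$, we can merge the blocks of a partition by letting each block choose an index independently from $W$ and joining the blocks that choose the same index. Write $P_W$ for the resulting transition matrix. If $Q$ is the generator of $\Pi$, then (see \cite{bs,pit})
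\begin{equation}\label{paint}
E[P_W]=e^{Q\log(1/\alpha)}\quad\text{when }W\sim\PD(\alpha,0).
\end{equation}
This is the only property of the coalescent that we use.

\subsection{A heuristic argument for Theorem \ref{light}}

Say that an individual is sampled with \emph{tilt} $\beta$ if it is chosen with probability proportional to $e^{\beta z}$. Our sample has tilt $0$. Parents are chosen with weight $e^z$, so the parent of an individual with tilt $\beta$ has tilt $\beta+1$, as long as the law of large numbers applies. Thus the tilt grows by one in each generation that we go back, and lineages do not merge.

This continues until the tilt reaches a critical value $\theta$, at which the weight is carried by the very fittest individuals. Large deviation theory gives $\theta\approx a_N$. The highest log fitnesses in a generation are close to a Poisson process with intensity proportional to $e^{-\theta z}$. Their parents have tilt $\theta+1$, and weighting such a Poisson process by $e^{(\theta+1)z}$ gives $\PD(\theta/(\theta+1),0)$. By (\ref{paint}), each further generation advances the coalescent by $\log(1+1/\theta)\approx1/a_N$.

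The critical tilt is random and changes with time. The argument needs it to drop by less than one per generation, and needs individuals far behind the front not to overtake it. Proving this from an arbitrary initial state is the main task, which is carried out in section \ref{front}.

\subsection{Comparison with equal effects}

For $\nu=\mu\delta_s$, the equation $K(a)=\log N$ gives $a\approx s^{-1}\log((\log N)/\mu)$. In the parameter range of \cite{schII}, this is asymptotic to the time scale $s^{-1}\log(s/\mu)$ found there. When $s$ is fixed and generations are discrete, however, several individuals can tie for the highest fitness. They produce simultaneous mergers, which the Bolthausen-Sznitman coalescent does not have. This is the source of Theorem \ref{lattice}.

\subsection{Connection with the random energy model}

The concentration of weight above a critical tilt is the freezing transition of Derrida's random energy model \cite{derrida}, whose Poisson-Dirichlet description is due to Ruelle \cite{ruelle}. It underlies the exponential model of \cite{bdmm} and its variants \cite{bd,cm,sw}. There each individual has infinitely many children, placed according to an exactly exponential intensity, which makes the genealogy solvable. These papers are the closest precedents for Theorem \ref{expo}. In our model the exponential shape is not built in, and under A1 its slope is chosen by the population. The Bolthausen-Sznitman coalescent was also obtained rigorously for branching Brownian motion with absorption in \cite{bbs}. The use of cumulant generating functions to follow a population under selection is classical; see \cite{burger}.

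\section{One generation of the process}\label{one}

\subsection{Tilted samples}

Let $L=\log N$. Let $\F_t$ be generated by the log fitnesses and parents of all individuals through generation $t$, and let $\mathcal Z$ be generated by the log fitnesses alone, in all generations. For $\beta\ge0$, define
$$\Lambda_t(\beta)=\log\sum_ie^{\beta z_i(t)},\qquad G_t^\beta(i)=e^{\beta z_i(t)-\Lambda_t(\beta)},$$
$$M_t=\max_iz_i(t),\qquad m_t=\Lambda_t(1)-L,\qquad x_t=M_t-m_t.$$
We call $x_t\in[0,L]$ the \emph{lead}, and $d_i=M_t-z_i(t)$ the \emph{depth} of individual $i$. This individual has on average $e^{x_t-d_i}$ children. Given $\F_t$, the expected number of children with log fitness at least $z$ is therefore
$$Y_t(z)=\sum_ie^{x_t-d_i}\bar F(z-z_i(t)).$$
The function
$$H_t(\beta)=\Lambda_t(\beta)-\beta M_t=\log\sum_ie^{-\beta d_i}$$
is convex and nonincreasing, with $0\le H_t\le H_t(0)=L$.

Let $S(G)=\sum_iG(i)^2$. Since $\log S(G_t^\beta)=\Lambda_t(2\beta)-2\Lambda_t(\beta)$ and $\Lambda_t$ is convex, $S(G_t^\beta)$ is nondecreasing in $\beta$. The log fitness of a sample from $G_t^\beta$ is stochastically nondecreasing in $\beta$.

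Given $\mathcal Z$, all individuals choose their parents independently. We write $p_t(\cdot\,|\,z)$ for the law of the parent of a member of generation $t+1$ with log fitness $z$. If $\xi$ has density $f$ on $(y_0,\infty)$, then
\begin{equation}\label{bayes}
p_t(i\,|\,z)\ \propto\ e^{-d_i}f(z-M_t+d_i)\qquad\text{for }z>M_t+y_0.
\end{equation}

When $K(\beta)<\infty$, let $P_\beta$ be the law of $\xi$ weighted by $e^{\beta\xi-K(\beta)}$. For $\F_t$-measurable $\beta$, the variable
\begin{equation}\label{omega}
\bar\omega=\exp\big(\Lambda_{t+1}(\beta)-\Lambda_t(\beta+1)+m_t-K(\beta)\big)
\end{equation}
has conditional mean one. The next lemma shows that a large lead forces it to be close to one, whatever the rest of the population looks like.

\begin{Lemma}\label{tilt}
Let $\beta\ge0$ be $\F_t$-measurable with $K(\beta)<\infty$, and let $1/N\le\eps\le1$. Suppose
\begin{equation}\label{cond}
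P_\beta\big(\beta\xi-K(\beta)-x_t>\log\eps\big)\le\eps.
\end{equation}
Then the following hold conditionally on $\F_t$.
\begin{enumerate}
\item We have $E|\bar\omega-1|\le3\sqrt\eps$.
\item Draw $n$ individuals independently from $G_{t+1}^\beta$. Up to an error $C_n\eps$ in total variation, they are distinct, and their parents and increments are all independent, with laws $G_t^{\beta+1}$ and $P_\beta$ respectively.
\end{enumerate}
\end{Lemma}

\begin{proof}
Give a child with log fitness $z$ the weight $\omega=Ne^{\beta z-\Lambda_t(\beta+1)+m_t-K(\beta)}$. The $N$ weights are i.i.d.\ with mean one and average $\bar\omega$. Weighting the law of the pair (parent, increment) by $\omega$ gives $\hat P=G_t^{\beta+1}\otimes P_\beta$. Because $\Lambda_t(\beta+1)\ge(\beta+1)M_t$ and $z\le M_t+\xi$, we have $\omega/N\le e^{\beta\xi-K(\beta)-x_t}$. Hence $\hat P(\omega>\eps N)\le\eps$.

The weights exceeding $\eps N$ contribute at most $\eps$ to the mean of $\bar\omega$. The average of the truncated weights has variance at most $\eps$. This gives part 1.

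For part 2, fix the parents and increments of $n$ distinct children, with weights $\omega_1,\dots,\omega_n\le\eps N$. They are drawn, in this order, with probability $\prod_k\omega_k/(N\bar\omega)$. The conditional mean of $\bar\omega$ is at most $1+n\eps$, so that of $\bar\omega^{-n}$ is at least $(1+n\eps)^{-n}$ by Jensen's inequality. Sum over the $N(N-1)\cdots(N-n+1)$ choices of children. On the set where all $n$ weights are at most $\eps N$, the law of a sample of distinct individuals thus dominates $(1-C_n\eps)\hat P^{\otimes n}$. This set has $\hat P^{\otimes n}$-measure at least $1-n\eps$.
\end{proof}

\subsection{Large deviations of the increments}

From here through section \ref{trace}, we assume either A1 or the hypotheses of Theorem \ref{lattice}, which we call the lattice case. Under A1, let $f$ be the density of $\xi$ on $(0,\infty)$. In the lattice case, let $f(y)=P(\xi=y)/s$, with $y$ restricted to multiples of $s$. Then (\ref{bayes}) holds with $y_0=0$. The positive constants $c$ and $C$ depend only on $\nu$ and $n$, and may change from line to line. We write $a=a_N$, and take $N$ large.

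Let $J(\beta)=\beta K'(\beta)-K(\beta)$. This function increases from $0$ to $\infty$.

\begin{Lemma}\label{growth}
For large $\beta$, we have $e^{c\beta}\le K(\beta)\le e^{\beta^C}$ and $\int|x|^3e^{\beta x}\nu(dx)\le\beta^CK(\beta)$. Also $K',K''\le\beta^CK$, and
$$K'\ge cK,\qquad K''\ge cK',\qquad J'\ge cJ,\qquad J=(1+O(1/\beta))\beta K'.$$
\end{Lemma}

\begin{proof}
Fix $r>0$ with $\nu([r,\infty))>0$. The measure $e^{\beta x}\nu(dx)$ has mass $R=K(\beta)+\nu(\mathbb R)\ge ce^{\beta r}$. Its mass below $r/2$ is $o(R)$. Its first three absolute moments over $(-\infty,0)$ are bounded. So are its mass and moments over $(\beta^C,\infty)$ when $C$ is large, because $p>1$. This gives the upper bounds and $K'\ge cR$. The Cauchy-Schwarz inequality gives $K''\ge(K')^2/R\ge cK'$. The claims about $J$ follow, since $J'=\beta K''$.
\end{proof}

It follows that $(\log L)^c\le a\le C\log L$. In particular, $L\ge e^{ca}$ exceeds every power of $a$. Also $J(a)$ lies between $L$ and $a^CL$, so for $x,x'\in[L/4a,2L]$,
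\begin{equation}\label{Jinv}
J^{-1}(x)=a+O(\log a),\qquad K'(J^{-1}(x))\sim\frac xa,\qquad |J^{-1}(x)-J^{-1}(x')|\le C\Big|\log\frac x{x'}\Big|.
\end{equation}

The next lemma is a saddle point estimate in the style of \cite{br}.

\begin{Lemma}\label{llt}
Let $\phi_\beta(y)=\sqrt{2\pi K''(\beta)}\,e^{\beta y-K(\beta)}f(y)$, and fix $k$. For large $\beta$, we have $\phi_\beta(y)\le2$ for all $y>0$, and $\phi_\beta(y)=1+O(e^{-c\beta})$ when $|y-K'(\beta)|\le\beta^k$.
\end{Lemma}

\begin{proof}
Put $B^2=K''(\beta)\ge e^{c\beta}$. It suffices to show that, uniformly in $y>0$,
\begin{equation}\label{gauss}
\phi_\beta(y)=e^{-(y-K'(\beta))^2/2B^2}+O(\beta^C/B).
\end{equation}
In the lattice case this is the local limit theorem for the Poisson distribution, so assume A1.

Under $P_\beta$, the variable $\xi$ is compound Poisson with intensity $e^{\beta x}\nu(dx)$. Let $\hat g(v)=\int_0^\infty e^{ivx+\beta x}g(x)\,dx$ and $R_+=\hat g(0)\ge e^{c\beta}$. Outcomes with no positive jump do not contribute to $y>0$. Those with one positive jump contribute a density at most $e^{-R_++\beta^C}$, which is negligible. The remaining outcomes have Fourier transform
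$$\psi(v)=\varphi_-(v)\,e^{-R_+}\big(e^{\hat g(v)}-1-\hat g(v)\big),$$
where $\varphi_-$ is the characteristic function of the sum of the negative jumps.

Let $v_0=\beta^{-C}$ with $C$ large. For $|v|\le v_0$, the function $\psi$ is within $(1+R_+)e^{-R_+}$ of the characteristic function $\varphi$ of $P_\beta$. By Lemma \ref{growth},
$$|\log\varphi(v)-ivK'(\beta)+B^2v^2/2|\le\beta^{C'}B^2|v|^3\le B^2v^2/4,$$
where $C'$ does not depend on the choice of $v_0$. Fourier inversion over $|v|\le v_0$ therefore gives the right-hand side of (\ref{gauss}).

For $|v|>v_0$, take $r$ as in the proof of Lemma \ref{growth}. The function $e^{\beta x}g(x)$ dominates $e^{\beta r}g(x)1_{\{x\ge r\}}$. Since this last factor is a fixed integrable function, the Riemann-Lebesgue lemma and a Taylor expansion at zero give
$$R_+-|\hat g(v)|\ge e^{\beta r}\Big(\int_r^\infty g(x)\,dx-\Big|\int_r^\infty e^{ivx}g(x)\,dx\Big|\Big)\ge ce^{\beta r}\min(v^2,1).$$
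Now $|\psi|\le|\hat g|^2e^{|\hat g|-R_+}$, and $\int|\hat g|^2\le e^{\beta^C}$ by Plancherel's theorem. Hence $B\int_{|v|>v_0}|\psi|\le\exp(\beta^C-ce^{\beta r}v_0^2)$, which is negligible.
\end{proof}

Combining this with the Chernoff bound, we have for large $\beta$ and all real $d$,
\begin{equation}\label{tails}
\bar F(K'(\beta)-d)\le e^{-J(\beta)+\beta d},\qquad \bar F(K'(\beta))\ge e^{-J(\beta)-\beta^C}.
\end{equation}

\section{The evolution of the fittest individuals}\label{front}

We say that an event is \emph{very likely} if its complement has probability $O(a^{-k})$ for every $k$, uniformly in the initial state and in time. The intersection of $a^C$ such events is very likely. Define
$$\theta_{t+1}=J^{-1}(x_t),\qquad \theta_-=J^{-1}(L/2a),\qquad \theta_+=J^{-1}(9L/a),\qquad \beta^*=J^{-1}(2L)+1.$$
Note that $\theta_{t+1}$ is $\F_t$-measurable. By (\ref{Jinv}), the three constants equal $a+O(\log a)$, and $\theta_+-\theta_-\le C$.

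Call generation $t$ \emph{regular} if
\begin{equation}\label{reg}
\theta_t,\theta_{t+1}\in[\theta_-,\theta_+],\qquad |\theta_{t+1}-\theta_t|\le\frac{C_0\log a}a,\qquad H_t(\theta_t)\le a^{C_0}.
\end{equation}
The goal of this section is the following result.

\begin{Prop}\label{regular}
There is a constant $C_0\ge1$ such that every generation $t\ge(\log L)^2$ is very likely regular.
\end{Prop}

\subsection{Estimates for a single step}

\begin{Lemma}\label{anystate}
Whatever the state of generation $t$, very likely $H_{t+1}(\beta^*)\le a^C$ and $x_{t+1}\ge L/2a$.
\end{Lemma}

\begin{proof}
Put $\beta=\beta^*-1$. We claim that for all real $y$ and $d\ge0$,
\begin{equation}\label{shift}
\bar F(y-d)\le e^{\beta d}\big(e^{a^C}\bar F(y)+N^{-2}\big).
\end{equation}
For $y\ge K'(\beta)$, use the first bound in (\ref{tails}) and $J(\beta)=2L$. For $y=K'(\beta')$ with $\beta'\le\beta$ larger than a fixed constant, use both bounds in (\ref{tails}) at $\beta'$. For smaller $y$, we have $\bar F(y)\ge c$.

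Let $b=\sup\{z:Y_t(z)\ge a\}$. Then $Y_t(b)\ge a$, so $M_{t+1}\ge b$ except with probability $e^{-a}$. Also $Y_t(b+1)\le a$, so (\ref{shift}) gives $Y_t(b-d)\le e^{a^C+\beta d}$ for $d\ge0$. It follows that
$$E\Big[\sum_ke^{\beta^*\min(z_k(t+1)-b,\,0)}\,\Big|\,\F_t\Big]\le e^{a^C}.$$
When $M_{t+1}\ge b$, the sum is at least $e^{H_{t+1}(\beta^*)}$. Markov's inequality gives the first claim.

By Jensen's inequality, $\Lambda_{t+1}(\beta^*)\ge L+\beta^*m_{t+1}$. This says that $\beta^*x_{t+1}\ge L-H_{t+1}(\beta^*)$, and the second claim follows.
\end{proof}

\begin{Lemma}\label{step}
Suppose $x_t\ge L/2a$, write $\theta=\theta_{t+1}$, and let $\beta$ be $\F_t$-measurable.
\begin{enumerate}
\item If $\beta=0$ or $1\le\beta\le\theta-1/5$, then (\ref{cond}) holds with $\eps=e^{-ca}$, and very likely
$$\Lambda_{t+1}(\beta)=\Lambda_t(\beta+1)-m_t+K(\beta)+O(1).$$
\item Very likely, $M_{t+1}\ge M_t+K'(\theta)-a^C$.
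\item If $0\le\beta\le\beta^*$, then very likely
\begin{align}
\Lambda_{t+1}(\beta)&\le\beta M_t+H_t(\beta+1)+x_t+K(\beta)+a,\label{markov}\\
H_{t+1}(\beta)&\le H_t(\beta+1)+K(\beta)-K(\theta)-(\beta-\theta)K'(\theta)+a^C.\label{Hrec}
\end{align}
\end{enumerate}
\end{Lemma}

\begin{proof}
Under $P_\beta$, the variable $\beta\xi-K(\beta)$ has mean $J(\beta)\le e^{-c/5}x_t$ and variance $\beta^2K''(\beta)\le a^CL$. By Chebyshev's inequality, it exceeds $x_t-a$ with probability at most $a^C/L\le e^{-ca}$. (For $\beta=0$ it is zero.) Part 1 now follows from Lemma \ref{tilt}.

The fittest individual has on average $e^{x_t}\bar F(K'(\theta)-d)$ children with increment at least $K'(\theta)-d$. As $x_t=J(\theta)$, Lemma \ref{llt} shows that this mean exceeds $a$ when $d=a^C$ with $C$ large. This gives part 2.

Markov's inequality applied to (\ref{omega}) gives (\ref{markov}). To get (\ref{Hrec}), subtract $\beta M_{t+1}$, and use part 2 and $x_t=\theta K'(\theta)-K(\theta)$.
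\end{proof}

\subsection{Proof of Proposition \ref{regular}}

By the Markov property, we may assume $t=\lceil(\log L)^2\rceil$. This is at most $a^C$. We can therefore work on the very likely event that Lemmas \ref{anystate} and \ref{step} apply at all times from $1$ to $t$, for each of the at most $a^C$ tilts used below. We denote these times by $u$.

\medskip\noindent{\bf Step 1: the size of the lead.} For integers $j\ge0$, let $\Delta_u(j)=\Lambda_u(j+1)-\Lambda_u(j)$, so that $\Delta_u(0)=m_u$. The numbers $M_u-\Delta_u(j)=H_u(j)-H_u(j+1)$ are nonnegative and nonincreasing in $j$, and their sum is at most $L$. Hence
\begin{equation}\label{Delta}
0\le M_u-\Delta_u(j)\le\min\Big(\frac L{j+1},\,H_u(j)\Big).
\end{equation}
Iterating part 1 of Lemma \ref{step} gives, for $j+h\le\theta_--1$ and $u>h$,
\begin{equation}\label{transport}
\Delta_u(j)=\Delta_{u-h}(j+h)+K(j+h)-K(j)+O(h).
\end{equation}
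Take $h=\lfloor a/4\rfloor$. Then $K(2h)\le Le^{-ca}$ by Lemma \ref{growth}. For $u\ge a$, it follows that
\begin{align*}
x_u&=(M_u-\Delta_u(h))+(\Delta_u(h)-\Delta_u(0))\\
&=(M_u-\Delta_u(h))+(\Delta_{u-h}(2h)-\Delta_{u-h}(h))+o(L/a).
\end{align*}
By (\ref{Delta}), each bracket is at most $L/(h+1)\le4L/a$. Thus $L/2a\le x_u\le9L/a$, and $\theta_{u+1}\in[\theta_-,\theta_+]$.

\medskip\noindent{\bf Step 2: a contraction.} Let $\beta_0=\lfloor\theta_-\rfloor-2$ and $w=\beta^*-\beta_0\le C\log a$. The function $H_u$ is convex and nonincreasing, and $H_u(\beta^*)\le a^C$. So for $\beta\ge\beta_0$ and $0<\delta\le1$,
\begin{equation}\label{contract}
H_u(\beta+\delta)\le(1-\delta/w)H_u(\beta)+a^C.
\end{equation}
By (\ref{Jinv}) and Lemma \ref{growth}, both $K(\theta_+)$ and $K'(\theta_+)$ are at most $CL/a^2$. Therefore (\ref{Hrec}) and (\ref{contract}) give, for $u\ge a$,
$$H_{u+1}(\beta_0)\le(1-1/w)H_u(\beta_0)+CL/a^2.$$
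Since $H_u\le L$, we obtain
\begin{equation}\label{Hbeta0}
H_u(\beta_0)\le\frac{CL\log a}{a^2}\qquad\text{for }u\ge2a.
\end{equation}

\medskip\noindent{\bf Step 3: the lead changes slowly.} Let $u\ge4a$. Apply (\ref{transport}) with $j=0$, first to $m_u$ with $h=\beta_0$ and then to $m_{u+1}$ with $h=\beta_0+1$. This gives
$$m_{u+1}-m_u=\Delta_{u-\beta_0}(\beta_0+1)-\Delta_{u-\beta_0}(\beta_0)+O(L/a^2).$$
By (\ref{Delta}), the difference on the right lies between $0$ and $H_{u-\beta_0}(\beta_0)$, which is bounded in (\ref{Hbeta0}).

Next, $M_{u+1}\ge M_u$ by part 2 of Lemma \ref{step}. Since $\beta_0M_{u+1}\le\Lambda_{u+1}(\beta_0)$, equations (\ref{markov}) and (\ref{Hbeta0}) give $M_{u+1}-M_u\le CL/a^2$. Hence $|x_{u+1}-x_u|\le CL(\log a)/a^2$. By Step 1 and (\ref{Jinv}),
$$|\theta_{u+2}-\theta_{u+1}|\le\frac{C\log a}a.$$

\medskip\noindent{\bf Step 4: the front dominates.} For $u\ge5a$, we now know that $\theta_{u+1}+1\ge\theta_u+1/2$. Take $\beta=\theta_{u+1}$ in (\ref{Hrec}). The terms involving $K$ cancel, and (\ref{contract}) gives
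$$H_{u+1}(\theta_{u+1})\le H_u(\theta_u+1/2)+a^C\le\Big(1-\frac1{2w}\Big)H_u(\theta_u)+a^C.$$
After $2w\log L$ further generations, $H_u(\theta_u)\le a^C$. Because $5a+2w\log L=o((\log L)^2)$, generation $t$ is regular if $C_0$ is large enough. \qed

\section{Tracing the ancestral lines back to the front}\label{trace}

\subsection{The parents of fit individuals}

Let $D=a^{C_0+1}$, and call an individual \emph{high} if its depth is at most $D$. If generation $t$ is regular and $\beta\ge\theta_t+1/5$, then
\begin{equation}\label{high}
\sum_{i:\,d_i>D}e^{-\beta d_i}\le e^{H_t(\theta_t)-D/5}\le e^{-a}.
\end{equation}
Thus a sample from $G_t^\beta$ is very likely high. We write $\|\cdot\|$ for the total variation norm.

\begin{Lemma}\label{parent}
Suppose generation $t$ is regular. Write $\theta=\theta_{t+1}$, and fix $k$.
\begin{enumerate}
\item If $\theta-3/4\le\beta\le\theta+1$ and $|z-M_t-K'(\beta)|\le a^k$, then $\|p_t(\cdot\,|\,z)-G_t^{\beta+1}\|\le e^{-ca}$.
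\item Let $\kappa=e^{H_t(\theta+1)}/\sqrt{2\pi K''(\theta)}$, so that $|\log\kappa|\le a^C$. The intensity $\sum_ie^{x_t-d_i}f(z-z_i(t))$ of children at $z=M_t+K'(\theta)+v$ equals $\kappa e^{-\theta v}(1+O(e^{-ca}))$ for $|v|\le a^k$. It is at most $2\kappa e^{-\theta v}$ whenever $z>M_t$.
\item For all real $v$, we have $Y_t(M_t+K'(\theta)+v)\le e^{a^C-\theta v}$. Very likely,
\begin{equation}\label{top}
|M_{t+1}-M_t-K'(\theta)|\le a^C.
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
For $z=M_t+K'(\beta)+v>M_t$, we have
$$e^{x_t-d_i}f(z-z_i(t))=\frac{e^{x_t-J(\beta)-\beta v}}{\sqrt{2\pi K''(\beta)}}\,e^{-(\beta+1)d_i}\,\phi_\beta\big(K'(\beta)+v+d_i\big).$$
By Lemma \ref{llt}, the last factor is always at most $2$, and it is $1+O(e^{-ca})$ if $i$ is high and $|v|\le a^k$. Since $\beta+1\ge\theta_t+1/5$, the other individuals are negligible by (\ref{high}). This gives part 1 by (\ref{bayes}), and part 2 because $x_t=J(\theta)$.

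The first bound in (\ref{tails}) gives $Y_t(M_t+K'(\theta)+v)\le e^{H_t(\theta+1)-\theta v}$. Together with part 2 of Lemma \ref{step}, this proves part 3.
\end{proof}

Set
$$W_t=G_t^{\theta_{t+1}+1}.$$
If generation $t$ is regular and (\ref{top}) holds, then a high member of generation $t+1$ has a parent whose law, given $\mathcal Z$, is within $e^{-ca}$ of $W_t$. That parent is very likely high as well.

The tilt in $W_t$ depends on generation $t$. The next lemma shows that it can be predicted one generation earlier.

\begin{Lemma}\label{predict}
For $t\ge(\log L)^2+1$, there is an $\F_{t-1}$-measurable $\hat\beta_t$ with $|\hat\beta_t-\theta_t-1|\le C(\log a)/a$ such that very likely $\|W_t-G_t^{\hat\beta_t}\|\le e^{-ca}$.
\end{Lemma}

\begin{proof}
Let $\hat x=M_{t-1}+K'(\theta_t)-\Lambda_{t-1}(2)+\Lambda_{t-1}(1)-K(1)$. By (\ref{top}) and part 1 of Lemma \ref{step} with $\beta=1$, very likely $|x_t-\hat x|\le a^C$. In that case $|\theta_{t+1}-J^{-1}(\hat x)|\le a^C/L\le e^{-ca}$ by (\ref{Jinv}).

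Take $\hat\beta_t=J^{-1}(\hat x)+1$. If this is undefined or violates the required bound, take $\hat\beta_t=\theta_t+1$ instead. By Proposition \ref{regular}, the first case is very likely. Changing the tilt by $e^{-ca}$ multiplies the weights $e^{-\beta d_i}$ of high individuals by $1+O(De^{-ca})$, and the others are negligible by (\ref{high}).
\end{proof}

\subsection{The ancestors of the sample}

We refer to generation $T-j$ as \emph{level} $j$. Fix $u>1$. By Proposition \ref{regular}, very likely all levels up to $ua+2$ are regular and satisfy (\ref{top}). We ignore the complementary event below. Let $j_1=\lceil\theta_+\rceil+2$, so that $j_1/a\to1$.

\begin{Prop}\label{delay}
With probability $1-o(1)$, all ancestors of the sample at level $j_1$ are high. Moreover,
\begin{equation}\label{nomerge}
P\big(\Pi_N(j_1)\ne\Pi_N(0)\big)\le o(1)+C\max_{T-j_1\le t\le T}E\big[S(G_t^{\theta_t+3})\big].
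\end{equation}
Up to an error $o(1)$ in total variation, and given $\mathcal Z$ and $\Pi_N(j_1)$, the process $(\Pi_N(j),\,j_1\le j\le ua)$ is a Markov chain whose step from $j-1$ to $j$ has transition matrix $P_{W_{T-j}}$.
\end{Prop}

\begin{proof}
Let $A_j=\{j\le\theta_{T-j}+2/3\}$. We claim that on $A_j$, given $\F_{T-j}$, no merger has occurred at levels below $j$, and the $n$ ancestors at level $j$ are independent with law $G_{T-j}^j$. More precisely, the expectation on $A_j$ of the total variation error in this statement is $O(a^{-k})$ for every $k$, uniformly in $j\le j_1$.

For $j=0$ the error is $O(1/N)$. Suppose $A_{j+1}$ occurs. By (\ref{reg}), we have $j\le\theta_{T-j}-1/4$. This inequality is $\F_{T-j-1}$-measurable and implies $A_j$. By part 1 of Lemma \ref{step}, we can apply part 2 of Lemma \ref{tilt} with $\beta=j$, which gives the claim for $j+1$ with an additional error $O(a^{-k})$. The claim follows by induction.

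The quantity $j-\theta_{T-j}$ increases by $1+o(1)$ when $j$ increases by one. Hence one of the events
$$B_j=\{-1/2\le j-\theta_{T-j}\le2/3\},\qquad \theta_--1\le j\le j_1-1,$$
occurs. There are boundedly many of them, so we may treat each separately. Fix $j$, and put $t=T-j-1$ and $\theta=\theta_{t+1}$. On $B_j$, we may take the ancestors at level $j$ to be independent samples from $G_{t+1}^j$. Two of them coincide with probability at most $S(G_{t+1}^{\theta+3})$.

Consider a sample from $G_{t+1}^{\theta-1/2}$. By Lemmas \ref{tilt} and \ref{step}, its parent has approximately the law $G_t^{\theta+1/2}$, and so is high. Its increment has approximately the law $P_{\theta-1/2}$, with mean $K'(\theta-1/2)$ and variance at most $a^CK'(\theta-1/2)$. By Lemma \ref{growth} and Chebyshev's inequality, its log fitness very likely exceeds $M_t+K'(\theta-3/4)$. By stochastic monotonicity, the same is true of a sample from $G_{t+1}^j$.

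In view of (\ref{top}), each ancestor at level $j$ therefore has log fitness $M_t+K'(\beta)$ for some $\beta\in[\theta-3/4,\theta+1]$. By Lemma \ref{parent}, its parent has a law within $e^{-ca}$ of $G_t^{\beta+1}$, and so is very likely high. By the Cauchy-Schwarz inequality and the monotonicity of $S$, two distinct ancestors choose the same parent with probability at most $S(G_t^{\theta_t+3})+Ce^{-ca}$.

From level $j+1$ onward, the remark after Lemma \ref{parent} applies. Given $\mathcal Z$, the ancestors stay high, and they choose parents independently from laws within $e^{-ca}$ of the corresponding $W_t$. There are boundedly many levels up to $j_1$, which gives (\ref{nomerge}). There are $O(a)$ levels up to $ua$, which gives the last assertion.
\end{proof}

\section{Coupling with the Bolthausen-Sznitman coalescent}\label{couple}

In this section we assume A1.

\begin{Lemma}\label{pd}
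Suppose generation $t$ is regular. Write $\theta=\theta_{t+1}$, and let $\beta\in[\theta+1/2,\theta+3]$ be $\F_t$-measurable. Given $\F_t$, the ranked weights of $G_{t+1}^\beta$ can be coupled with a $\PD(\theta/\beta,0)$ sequence so that very likely their $\ell^1$ distance is at most $e^{-ca}$.
\end{Lemma}

\begin{proof}
Let $b=M_t+K'(\theta)+\theta^{-1}\log(\kappa/\theta)$, and let $D'=a^k$ with $k$ large. Integrating part 2 of Lemma \ref{parent} gives
\begin{equation}\label{Yexp}
Y_t(b+v)=e^{-\theta v}(1+O(e^{-ca}))\qquad\text{for }|v|\le2D'.
\end{equation}
The log fitnesses of the children are i.i.d.\ with tail $Y_t/N$, which is continuous on $(M_t,\infty)$. We can therefore construct their ranked values $z_{(1)}\ge z_{(2)}\ge\cdots$ so that $Y_t(z_{(l)})=N\Gamma_l/\Gamma_{N+1}$ whenever $z_{(l)}>M_t$, with $(\Gamma_l)$ as in section \ref{bs}.

Very likely, $e^{-a}\le\Gamma_1\le a$ and $|\Gamma_{N+1}/N-1|\le N^{-1/3}$. Note that $e^{\theta D'}=N^{o(1)}$. By (\ref{Yexp}), every $l$ with $\Gamma_l\le e^{\theta D'}$ then satisfies
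$$e^{\beta(z_{(l)}-b)}=\Gamma_l^{-\beta/\theta}(1+O(e^{-ca})),$$
and every other $l$ has $z_{(l)}\le b-D'/2$.

By part 3 of Lemma \ref{parent}, the sum of $e^{\beta(z-b)}$ over children with $z\le b-D'/2$ has mean at most $e^{a^C-D'/4}$. The sum of $\Gamma_l^{-\beta/\theta}$ over $\Gamma_l>e^{\theta D'}$ has mean at most $2\theta e^{-D'/2}$. For $k$ large, both sums are very likely at most $e^{-a}$, whereas $\Gamma_1^{-\beta/\theta}\ge a^{-2}$. Normalizing the weights gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{light}]
Lemma \ref{pd} gives $E[S(G_t^{\theta_t+3})]=O(1/a)$ for the generations in (\ref{nomerge}). Hence $\Pi_N(j_1)$ consists of singletons with probability tending to one.

Next let $t=T-j$, where $j_1<j\le ua$. The entries of $P_W$ are Lipschitz in $W$ for the $\ell^1$ norm. By Lemmas \ref{predict} and \ref{pd} and equation (\ref{paint}), the matrix $E[P_{W_t}|\F_{t-1}]$ very likely differs from $\exp(Q\log(\hat\beta_t/\theta_t))$ by $O(a^{-2})$. On regular generations, $\log(\hat\beta_t/\theta_t)=1/a+O((\log a)/a^2)$. Thus, for all partitions $\pi$ and $\pi'$,
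\begin{equation}\label{kernel}
E\Big|E\big[P_{W_t}(\pi,\pi')\,\big|\,\F_{t-1}\big]-e^{Q/a}(\pi,\pi')\Big|\le\frac{C\log a}{a^2}.
\end{equation}

The chain of Proposition \ref{delay}, started from the singletons $\pi_0$, follows a path $\pi_0,\dots,\pi_l$ with probability
$$E\Big[\prod_{i=1}^lP_{W_{T-j_1-i}}(\pi_{i-1},\pi_i)\Big].$$
All factors after the first are $\F_{T-j_1-2}$-measurable, and their product sums to one over $\pi_2,\dots,\pi_l$. By (\ref{kernel}), replacing the first factor by $e^{Q/a}(\pi_0,\pi_1)$ changes the law of the path by $O((\log a)/a^2)$ in total variation. We then replace the second factor, and so on, for $O(a)$ steps.

It follows that $(\Pi_N(j),0\le j\le ua)$ is within $o(1)$ in total variation of $(\Pi((j-j_1)_+/a),0\le j\le ua)$. Since $a\to\infty$ and $j_1/a\to1$, and $u$ is arbitrary, the theorem follows.
\end{proof}

\section{Exponential and heavy tails}\label{expsec}

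Here we assume A2 or A3, and we put $\gamma=0$ under A3. In both cases $\bar F(y+v)/\bar F(y)\to e^{-\gamma v}$ as $y\to\infty$. Iterating this shows that, for every $\delta>0$,
\begin{equation}\label{potter}
Y_t(z-d)\le C_\delta e^{(\gamma+\delta)d}\,Y_t(z)\qquad\text{for all real }z\text{ and }d\ge0.
\end{equation}
The individuals with $z_i(t)\ge m_t-1$ carry at least half of the total fitness. So for fixed $y$,
$$Y_t(M_t+y)\ge\max\big\{e^{x_t}\bar F(y),\ \tfrac N2\bar F(y+x_t+1)\big\}.$$
This tends to infinity as $N\to\infty$, uniformly in the state of generation $t$.

Fix $\lambda>0$, and let $b_\lambda=\sup\{z:Y_t(z)\ge\lambda\}$. Then $b_\lambda-M_t\to\infty$. Applying the limit for $\bar F$ to each term of $Y_t$ gives
\begin{equation}\label{Ylim}
Y_t(b_\lambda+v)\to\lambda e^{-\gamma v}\qquad\text{for each real }v.
\end{equation}
Both limits are uniform in the state.

\subsection{Proof of Theorem \ref{expo} under A2}

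\begin{Lemma}\label{explem}
Let $\beta>\gamma$. The following hold given $\F_t$, uniformly in the state, as $N\to\infty$. The variables $M_{t+1}-M_t$ and $x_{t+1}$ tend to infinity in probability. The variable $H_{t+1}(\beta)$ and the depth of a sample from $G_{t+1}^\beta$ are tight. The ranked weights of $G_{t+1}^\beta$ converge in law, in $\ell^1$, to $\PD(\gamma/\beta,0)$.
\end{Lemma}

\begin{proof}
By (\ref{Ylim}), the points $z_k(t+1)-b_1$ converge to a Poisson process with intensity $\gamma e^{-\gamma v}\,dv$, and their maximum is tight. By (\ref{potter}), the expected sum of $e^{\beta(z-b_1)}$ over children with $z\le b_1-d$ tends to zero as $d\to\infty$, uniformly in $N$. This gives everything except the claim about $x_{t+1}$. For that, note that $e^{-x_{t+1}}$ is at most $e^{-d}$ plus the fraction of individuals with depth at most $d$, and this fraction tends to zero for each $d$.
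\end{proof}

By A2, the ratio $f(y+d)/f(y)$ tends to $e^{-\gamma d}$ as $y\to\infty$, and is at most $Ce^{-(\gamma-1/4)d}$ for large $y$ and all $d\ge0$. Hence (\ref{bayes}) gives
\begin{equation}\label{expparent}
\|p_t(\cdot\,|\,z)-G_t^{\gamma+1}\|\to0\qquad\text{as }z-M_t\to\infty,
\end{equation}
uniformly over states in which $H_t(\gamma+1/2)$ is bounded by a given constant. By Lemma \ref{explem}, this last quantity is tight for $t\ge1$.

We show by induction that, for $j\le j_0$ and up to an error $o(1)$, there is no merger at levels below $j$ and the ancestors at level $j$ are independent samples from $G_{T-j}^j$. Suppose this holds for some $j\le\gamma$, and put $t=T-j-1$.

If $K(j)<\infty$, which is always true when $j<\gamma$, then the step to $j+1$ follows from Lemma \ref{tilt}, because $x_t\to\infty$.

The remaining case is $j=\gamma\ge1$ with $K(\gamma)=\infty$. For each $\delta>0$, we have $S(G_{t+1}^\gamma)\le S(G_{t+1}^{\gamma+\delta})$, whose mean tends to $\delta/(\gamma+\delta)$. So the ancestors at level $j$ are distinct with probability tending to one. Fix $y$. Given $\F_t$, the expected sum of $e^{\gamma z}$ over children with $z\le M_t+y$ is at most
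$$e^{x_t+\gamma M_t}\sum_ie^{-(\gamma+1)d_i}\,e^{(y+d_i)/4+K(\gamma-1/4)}\le C_y\,e^{x_t+\gamma M_t+H_t(\gamma+1/2)}.$$
On the other hand, the fittest individual has about $e^{x_t}\to\infty$ children, and $E[e^{\gamma\xi}]=\infty$. By the law of large numbers, $e^{\Lambda_{t+1}(\gamma)-x_t-\gamma M_t}\to\infty$ in probability. Thus a sample from $G_{t+1}^\gamma$ has $z-M_t\to\infty$ in probability, and (\ref{expparent}) completes the induction.

Since $j_0>\gamma$, Lemma \ref{explem} shows that the ancestors at level $j_0$ have tight depths and that (\ref{expparent}) applies to them. The same then holds at each subsequent level. So, up to an error $o(1)$, the mergers at level $j_0$ are governed by $G_{T-j_0}^{j_0}$, and those at level $j>j_0$ by $G_{T-j}^{\gamma+1}$. The convergence in Lemma \ref{explem} is uniform in the preceding state. Therefore these weight sequences converge jointly to independent sequences with laws $\PD(\gamma/j_0,0)$ and $\PD(\gamma/(\gamma+1),0)$ respectively. The result follows from (\ref{paint}). \qed

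\subsection{Proof of Theorem \ref{expo} under A3}

Take $t=T-2$, and fix $\lambda$ and $d$. We have $M_{t+1}\ge b_\lambda$ with probability at least $1-e^{-\lambda}$. By A3, $Y_t(z-d)-Y_t(z+d+1)\to0$ uniformly in $z\ge b_\lambda$. So with probability tending to one, no child at or above $b_\lambda$ has another child within distance $d$.

On these two events, consider the total fitness of all children but the fittest, divided by $e^{M_{t+1}}$. Each child above $b_\lambda-d$ contributes at most $e^{-d}$, and the expected number of such children tends to $\lambda$. By (\ref{potter}), the remaining children contribute at most $C\lambda e^{-d/2}$ in expectation. Let $N\to\infty$, then $d\to\infty$, and then $\lambda\to\infty$. We find that the largest weight of $G_{T-1}^1$ tends to one in probability. The parents of the sample are independent with this law. \qed

\subsection{Examples}\label{examples}

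Write $\xi=\xi_+-\xi_-$, where $\xi_+$ is the sum of the beneficial effects. The density and the tail of $\xi$ at $y>0$ are averages of those of $\xi_+$ at the points $y+\xi_-\ge y$. It therefore suffices to check A2 or A3 for $\xi_+$.

If the beneficial effects are gamma with shape $k$ and rate $\gamma$, then $\xi_+$ has density $e^{-\gamma y}h(y)$, where $h(y)$ is proportional to $\sum_{l\ge1}C^ly^{lk-1}/(l!\,\Gamma(lk))$. The ratio of successive terms is less than $1/2$ once $l$ exceeds a constant times $y^{k/(k+1)}$. Hence $h'/h\to0$, and A2 holds.

If the beneficial effects are subexponential, then $P(\xi_+>y)\sim\nu((y,\infty))$ by \cite{egv}. Subexponential tails satisfy the limit in A3, so A3 holds.

\section{Mutations of equal effect}\label{latsec}

We now prove Theorem \ref{lattice}. Sections \ref{front} and \ref{trace} apply. Four lineages that choose parents from $W_t$ form the partitions $\{\{1,2\},\{3,4\}\}$ and $\{\{1,2,3\},\{4\}\}$ with respective probabilities
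$$X_t=\sum_{i\ne j}W_t(i)^2W_t(j)^2,\qquad X_t'=\sum_{i\ne j}W_t(i)^3W_t(j).$$
The next lemma says that triple mergers cannot occur without simultaneous mergers.

\begin{Lemma}\label{ratio}
For $t\ge(\log L)^2+1$, very likely $E[X_t'|\F_{t-1}]\le CE[X_t|\F_{t-1}]+a^{-2}$.
\end{Lemma}

\begin{proof}
We may assume that generation $t-1$ is regular. By Lemma \ref{predict}, we may replace $W_t$ by $G_t^\beta$ with $\beta=\hat\beta_t$. Put $\theta=\theta_t$, and condition on $\F_{t-1}$.

By part 2 of Lemma \ref{parent}, there is a lattice point $b$ at which the expected number $\lambda$ of children satisfies $|\log\lambda|\le s\theta/2+1$. The expected number at $b-ls$ is $\lambda e^{ls\theta}(1+O(e^{-ca}))$ for $|l|\le a^k$, where $k$ is large and fixed. The number $Z$ of children at $b$ is Poisson with mean $\lambda$, up to an error $\lambda/N$ in total variation. Very likely there are no children above $b$.

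Give a child with log fitness $z$ the weight $e^{\beta(z-b)}$. For $1\le l\le a^k$, the number of children at $b-ls$ has mean at least $ce^{s\theta/2}$. By Chebyshev's inequality, it is very likely within a factor $1+O(e^{-ca})$ of this mean. Children further down are negligible by part 3 of Lemma \ref{parent}. So the children below $b$ very likely have total weight $\rho\lambda(1+O(e^{-ca}))$, where
$$\rho=\sum_{l\ge1}e^{-ls(\beta-\theta)}\in[c,C].$$
Each of them holds a fraction at most $Ce^{-s\beta}/\lambda\le e^{-ca}$ of the total weight. Thus, very likely and up to errors $O(e^{-ca})$,
$$X_t=\frac{Z(Z-1)}{(Z+\rho\lambda)^4},\qquad X_t'=\frac{Z(Z-1)+\rho\lambda Z}{(Z+\rho\lambda)^4}.$$
For a Poisson variable we have $\lambda E[h(Z)]=E[Zh(Z-1)]$. Hence
$$E\Big[\frac{\rho\lambda Z}{(Z+\rho\lambda)^4}\Big]=\rho E\Big[\frac{Z(Z-1)}{(Z-1+\rho\lambda)^4}\Big]\le16\rho E\Big[\frac{Z(Z-1)}{(Z+\rho\lambda)^4}\Big],$$
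and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Suppose the convergence holds along a subsequence for every $n$. All sums and products below run over the generations at levels between $2a$ and $3a$.

Realize the chain of Proposition \ref{delay} with variables $I_{t,1},I_{t,2},\dots$ that are independent given $\mathcal Z$ and have law $W_t$. The $l$th block, in order of least elements, chooses $I_{t,l}$. The event that $I_{t,1}=I_{t,2}\ne I_{t,3}=I_{t,4}$ for some $t$ in our range has probability $E[1-\prod(1-X_t)]$. On this event, either the chain makes two mergers in a single step, or it has fewer than four blocks at level $\lfloor3a\rfloor$.

The first possibility has vanishing probability, by the assumed Skorohod convergence. The probability of the second tends to the probability that $\Pi(2)$ has fewer than four blocks. By (\ref{paint}), this tends to zero as $n\to\infty$. Since $X_t$ does not depend on $n$, we conclude that $\sum X_t\to0$ in probability.

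A sum of adapted $[0,1]$-valued variables tends to zero in probability if and only if the sum of their conditional expectations does. To see this, stop when the sum that is known to vanish first exceeds one, and note that the two stopped sums have the same mean. Applying this fact twice, together with Lemma \ref{ratio}, gives $\sum X_t'\to0$ in probability.

For $n=4$, a jump from the singletons to $\{\{1,2,3\},\{4\}\}$ at a level between $2a$ and $3a$ therefore has vanishing probability. However, $\Pi$ makes this jump during the time interval $(1,2)$ with positive probability. This is a contradiction.
\end{proof}

\end{document}
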